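# The order of magnitude of the Ramsey number $r(4,t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $r(4,t)=\Theta(t^3/\log^2t)$. More generally, we determine $r(s_1,\dots,s_k,t)$ up to a constant factor whenever all $s_i\in\{3,4\}$. The colourings are pulled back along random maps into a generalized hexagon. The main new tool is a container theorem that saves a logarithmic factor over the usual one.

## 1. Introduction

Let $r(s_1,\dots,s_k,t)$ be the least $M$ such that every $(k+1)$-colouring of the edges of $K_M$ contains a $K_{s_i}$ in some colour $i\le k$, or a $K_t$ in the last colour.

**Previous results.** Ajtai, Komlós and Szemerédi [1] proved that $r(s,t)=O(t^{s-1}/\log^{s-2}t)$ for fixed $s$. Kim [11] showed that this is sharp for $s=3$. Mattheus and Verstraete [13] proved $r(4,t)=\Omega(t^3/\log^4t)$, and Bradač [5] proved $r(s,t)=\Omega(t^{s-1}/\log^{2s-4}t)$ for all $s$. Two preprints of OpenAI [14] give $r(s,t)=t^{s-1}/(\log t)^{s-2+o(1)}$ for $s\ge5$. From these, Chen [7] and Lin and Zhang [12] deduced the best previous bound for $s=4$,
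$$r(4,t)\ge t^3/(\log t)^{2+o(1)}.$$
Lin and Zhang record the conjecture that the upper bound is sharp up to a constant factor. We prove it.

**Theorem 1.** $r(4,t)=\Theta(t^3/\log^2t)$.

This is a special case of the following result.

**Theorem 2.** Fix $s_1,\dots,s_k\in\{3,4\}$ and let $S=\sum_i(s_i-2)$. Then
$$r(s_1,\dots,s_k,t)=\Theta\big(t^{S+1}/\log^St\big).$$

The upper bound is proved, unconditionally, by He and Wigderson [9, Appendix B]. Their conditional lower bound, combined with the pseudorandom $K_4$-free graphs of Han, Ihringer and Van Maldeghem [8], gives $\Omega(t^{S+1}/\log^{2S}t)$. The case where all $s_i=3$ was settled by Andrades, Campos and Morris [3]. Our lower bound is new whenever some $s_i=4$.

**Method.** We follow the scheme of Sawin [15], which builds on Alon and Rödl [2] and Wigderson [17]. Each of the first $k$ colours is pulled back from a clique-free graph along an independent random map. The target graph may itself be random, and what matters is the probability that a random tuple of its vertices is independent. We bound this probability after passing to a suitable subtuple of linear size.

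Our target is a blow-up of a generalized hexagon, thinned by random bipartitions as in [13]. The use of this hexagon to avoid $K_4$ is due to [8], and we reprove the property we need in Lemma 3. The strategy of describing a sparse pair of sets cheaply through random samples is inspired by [14].

The hexagon has about $q^5$ points, and the graph on them has density about $1/q$. The usual container argument specifies a container of size $O(q^3)$ by $O(q\log q)$ points. We need a description that costs only as much as $O(q)$ points. Section 4 obtains one by repeatedly squaring the density of the container, using fewer sample points in each round. Section 3 supplies the geometric input.

Throughout, $q$ is a sufficiently large prime with $q\equiv2\pmod3$, so cubing is a bijection of $\mathbb F_q$. Logarithms are natural, and implicit constants are absolute unless indicated.

## 2. The hexagon

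We work in the dual of the split Cayley hexagon of order $q$. Distances are measured in its point–line incidence graph. Two points are *collinear*, *special* or *opposite* if their distance is $2$, $4$ or $6$ respectively. We use four standard facts. See [16] and [6, §6.5] for the first three, and [10, 4] for the fourth.

**(H1)** There are $n=(q^6-1)/(q-1)$ points and $n$ lines. The incidence graph is $(q+1)$-regular, with diameter $6$ and girth $12$. Its eigenvalues other than $\pm(q+1)$ are $\pm\sqrt{3q}$, $\pm\sqrt q$ and $0$.

**(H2)** The automorphism group is transitive on ordered pairs of opposite points.

**(H3)** The points can be represented by vectors in $\mathbb F_q^{21}$ so that a fixed bilinear form vanishes exactly on the non-opposite pairs. (Our points are lines of a quadric in $\mathrm{PG}(6,q)$. Two of them are opposite exactly when the $2\times2$ pairing between them is nonsingular. Take Plücker coordinates.)

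**(H4)** Let $E=\mathbb F_q^2$, viewed as the space of linear forms in two variables, with determinant $[\cdot,\cdot]$. Let $\omega$ be the alternating form on binary cubics with $\omega(a^3,b^3)=[a,b]^3$. Let $\Gamma$ be the group of pairs $(v,c)$, with $v$ a binary cubic and $c\in\mathbb F_q$, under
$$(v,c)(v',c')=(v+v',\,c+c'+\omega(v,v')).$$
For nonzero $\ell\in E$, taken up to scalars, define the subgroups
$$A_1(\ell)=\{(v,0):\ell^3\mid v\},\qquad A_2(\ell)=\{(v,0):\ell^2\mid v\},$$
$$A_3(\ell)=\{(v,c):\ell^2\mid v\},\qquad A_4(\ell)=\{(v,c):\ell\mid v\}.$$
The points of the hexagon are a symbol $\infty$, the cosets $A_4(\ell)g$ and $A_2(\ell)g$, and the elements $g\in\Gamma$. The lines are symbols $L_\ell$ and the cosets $A_3(\ell)g$ and $A_1(\ell)g$. The incident pairs are the consecutive terms of the sequences
$$\infty,\quad L_\ell,\quad A_4(\ell)g,\quad A_3(\ell)g,\quad A_2(\ell)g,\quad A_1(\ell)g,\quad g.$$
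Thus $\Gamma$ is the set of points opposite $\infty$, and it acts on the hexagon by right multiplication.

The *cone* $z^\perp$ consists of $z$ and the $q^2+q$ points collinear with it. A special pair lies in exactly one cone $z^\perp$, and we call $z$ its *midpoint*. Let $N(x)$ be the set of points not opposite $x$, including $x$ itself. For a set or tuple $Y$, let $N(Y)=\bigcap_{y\in Y}N(y)$.

Shortest paths of length at most $5$ are unique. This has two consequences.

**(P1)** If a line contains two points of $N(x)$, then it is within distance $3$ of $x$, and so all its points lie in $N(x)$.

**(P2)** If $x,y$ are special with midpoint $z$, then every $v\in N(x,y)\setminus z^\perp$ is opposite $z$. Indeed, if $v$ were special to $z$, then by (P1) both lines $zx$ and $zy$ would lie on the shortest path from $z$ to $v$.

By (P1), an element of $\Gamma$ is non-opposite to the point $A_4(\ell)g$ exactly when it belongs to this coset.

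### Spectral estimates

Put $p=|N(x)|/n=(q^5-1)/(q^6-1)$, so that $1/(2q)\le p\le1/q$. The collinearity matrix $A$ has nontrivial eigenvalues $2q-1$, $-1$ and $-q-1$. The non-opposition matrix is $A^2-(q-2)A-(q^2+q-1)I$, so its nontrivial eigenvalues are $\pm q^2$. Write $\kappa(x,h)=p-\mathbf 1[h\in N(x)]$. For every real function $\phi$ on the points, we get
$$\sum_x\Big(\sum_h\kappa(x,h)\phi(h)\Big)^2\le q^4\sum_h\phi(h)^2.\tag{1}$$

Next, let $T$ be a set of points or a set of lines, let $j\in\{1,3\}$, and let $w\ge2(q+1)^j|T|/n$. The number of elements of the other type that are within distance $j$ of at least $w$ members of $T$ is at most
$$4(3q)^j|T|/w^2.\tag{2}$$
To see this, consider the number of walks of length $j$ from such an element to $T$. Its mean is $(q+1)^j|T|/n$, and by (H1) its squared deviations sum to at most $(3q)^j|T|$.

## 3. Common neighbourhoods

**Lemma 3.** Let $x,y$ be special with midpoint $z$, and let $w\in N(x,y)\setminus z^\perp$. Then $N(x,y,w)\setminus z^\perp$ has at most $2q$ points. For each such point $v$, one of $\{x,w,v\}$ and $\{y,w,v\}$ lies in a cone.

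In particular, among any four pairwise special points, some three lie in a cone.

*Proof.* By (P2) and (H2), assume that $z=\infty$ and $w=1\in\Gamma$. Then $x=A_4(\ell)$ and $y=A_4(m)$ with $\ell,m$ independent. By (P2), $v$ is an element of $\Gamma$, and its cubic is divisible by $\ell m$.

By (H4), every element of $\Gamma\cap N(1)$ lies in some $A_2(a)$ or equals $(b^3,0)(a^3,0)$ with $a,b$ independent. The cubic $a^3+b^3=(a+b)(a^2-ab+b^2)$ has only one linear factor over $\mathbb F_q$, because $q\equiv2\pmod 3$. Hence $v=(\nu\ell^2m,0)$ or $v=(\nu\ell m^2,0)$ for some $\nu\in\mathbb F_q$. In the first case the point $A_2(\ell)$ is collinear with $x,w,v$. In the second, $A_2(m)$ is collinear with $y,w,v$. ∎

**Lemma 4.** Let $h_1,\dots,h_4$ be pairwise opposite. There are $q+1$ lines at distance $3$ from $h_1$ that cover all but $O(q)$ points of $N(h_1,\dots,h_4)$.

*Proof.* Assume that the four points are $\infty,1,g,g'$. We use the lines $A_3(\ell)$. By (H4),
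$$\Gamma\cap N(A_2(\ell))=A_3(\ell)\cup\bigcup_{b\in E}(b^3,0)A_2(\ell).\tag{3}$$
Therefore every point of $N(\infty,1)$ off these lines has the form
$$y(\ell,m)=A_2(\ell)(m^3,0),\qquad[\ell,m]=1.$$

*An equation for $N(g)$.* For such a basis $\ell,m$, write $v=v_0m^3+3v_1m^2\ell+3v_2m\ell^2+v_3\ell^3$. Then
$$\omega(v,v')=v_3v_0'-3v_2v_1'+3v_1v_2'-v_0v_3'.$$
Every $(v,c)$ in the set (3) satisfies
$$cv_0+J=0,\qquad\text{where }J=v_0^2v_3-3v_0v_1v_2+2v_1^3.\tag{4}$$
This is clear on $A_3(\ell)$, where $v_0=v_1=0$. On $(b^3,0)A_2(\ell)$ with $b=\alpha m+\beta\ell$, it follows from $v_0=\alpha^3$, $v_1=\alpha^2\beta$ and $c=3v_1v_2-v_0v_3-2\alpha^3\beta^3$.

Let $g=(v,c)$. If $y(\ell,m)\in N(g)$, then (4) holds for $g(-m^3,0)=(v-m^3,c-v_3)$. Expanding gives
$$(cv_0+J)-\big(c+3(v_0v_3-v_1v_2)\big)+2v_3=0.$$

Here $v_0=\omega(\ell^3,v)$ and $v_3=\omega(v,m^3)$. Up to sign, $v_0v_3-v_1v_2$ is the middle coefficient of the classical Hessian of the cubic form $a\mapsto\omega(a^3,v)$, and $J$ is the leading coefficient of its cubic covariant. So these quantities equal $H_v(\ell,m)$ and $J_v(\ell)$, for a symmetric bilinear form $H_v$ and a cubic form $J_v$ that depend only on $v$. These forms are homogeneous in $v$ of degrees $2$ and $3$. If $H_v=0$ then $v$ is a cube, and if $v$ is a cube then $J_v=0$.

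Our equation becomes
$$Q(\ell)-B(\ell,m)+2\omega(v,m^3)=0,\tag{5}$$
where
$$Q(\ell)=c\,\omega(\ell^3,v)+J_v(\ell),\qquad B(\ell,m)=c[\ell,m]+3H_v(\ell,m).$$
If $v=0$, then $c\ne0$ and (5) has no solutions, so we are done. Assume therefore that the cubics of both $g$ and $g'$ are nonzero.

*Irreducibility.* We first show that $Q\ne0$. Suppose otherwise, and let $\ell$ be any linear factor of $v$ over $\overline{\mathbb F}_q$. Then $v_0=0$ and $0=Q(\ell)=2v_1^3$, so $\ell^2\mid v$. Hence $v$ is a cube, so $J_v=0$ and then $c=0$. This makes $g$ collinear with $1$, a contradiction.

Now let $\ell,m$ be unrestricted, and consider the polynomial in five variables
$$P_g(\ell,m,\tau)=[\ell,m]\big(\tau^2Q(\ell)-\tau B(\ell,m)\big)+2\omega(v,m^3).$$
As a polynomial in $\tau$, its leading and constant coefficients are coprime. The prime $[\ell,m]$ divides the leading coefficient exactly once, divides the middle coefficient, and does not divide the constant coefficient. By Eisenstein's criterion applied to the reversed polynomial, $P_g$ is absolutely irreducible. So is $P_{g'}$.

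These two polynomials are not proportional. Suppose that $P_{g'}=\nu P_g$, where $g'=(v',c')$. The constant coefficients give $v'=\nu v$. The alternating and symmetric parts of $B$ give $c'=\nu c$ and $\nu^2H_v=\nu H_v$. Since $\nu\ne0,1$, we get $H_v=0$ and hence $J_v=0$. The leading coefficients now give $\nu^2c=\nu c$. Thus $c=0$ and $Q=0$, a contradiction.

*Counting.* The common zeros of $P_g$ and $P_{g'}$ form a variety of dimension at most $3$ and bounded degree. It has $O(q^3)$ points over $\mathbb F_q$. If $y(\ell,m)\in N(g,g')$, then (5) shows that $(\alpha\ell,\beta m,\beta/\alpha^2)$ is a common zero for all $\alpha,\beta\in\mathbb F_q^*$. This zero determines $\alpha^3$, and hence $\alpha,\beta,\ell,m$. So there are $O(q^3)/(q-1)^2=O(q)$ such points $y(\ell,m)$. ∎

**Lemma 5.** Let $U$ be a set of at most $q^3$ points and let $0<\eta\le1$. There is a set $B_\eta$ of $O(\eta^{-8}q^3)$ points that meets every $18$-point set $H$ with $|U\cap N(H)|\ge\eta q^2$.

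*Proof.* If $\eta<q^{-1/4}$, take all points. Otherwise, call a line *heavy* if at least $\eta q^2/2$ points of $U$ are within distance $3$ of it. Call it *rich* if it contains at least $\eta q/5$ points of $U$. By (2), there are $O(\eta^{-2}q^2)$ lines of each kind.

Let $B_\eta$ consist of the points on heavy lines and the points within distance $3$ of at least $\eta q/5$ rich lines. By (2) again, $|B_\eta|=O(\eta^{-4}q^3)$. All three uses of (2) are valid because $\eta\ge q^{-1/4}$.

If $H$ contains two collinear points, their line is heavy by (P1). Otherwise, since $r(4,4)=18$, it contains points $h_1,\dots,h_4$ that are pairwise special or pairwise opposite.

Suppose they are pairwise special, and let $z$ be the midpoint of $h_1,h_2$. We claim that $|N(H)\setminus z^\perp|\le2q$. If $h_3$ or $h_4$ is outside $z^\perp$, this is Lemma 3. If not, take $z=\infty$. By (P2), $N(H)\setminus z^\perp$ lies in an intersection of cosets of four distinct groups $A_4(\ell)$. A nonzero cubic cannot have four distinct linear factors, so this intersection has at most $q$ elements. The claim shows that $|U\cap z^\perp|\ge\eta q^2/2$, so the line $zh_1$ is heavy.

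Suppose they are pairwise opposite. The $q+1$ lines of Lemma 4 cover at least $\eta q^2/2$ points of $U$, and those that are not rich cover at most $\eta q^2/4$. So at least $\eta q/5$ of them are rich, and $h_1\in B_\eta$. ∎

## 4. Describing a sparse pair

For probability measures $\mu,\mu'$ on the points, put
$$\lambda_\mu(x)=\mu(N(x))/p,\qquad d(\mu,\mu')=\mathbb E_{x\sim\mu'}\lambda_\mu(x)=d(\mu',\mu).$$
We identify a nonempty set with its uniform measure. By (1),
$$\sum_x(\lambda_U(x)-1)^2\le\frac{4q^6}{|U|},\qquad\text{and so}\qquad\big|\{\lambda_U\le1/2\}\big|\le\frac{16q^6}{|U|}.\tag{6}$$

The *$\alpha$-filter* of a sequence of points with empirical measure $\hat\mu$ is the set $\{x:\lambda_{\hat\mu}(x)\le\alpha\}$. Let $F$ be the $\alpha$-filter of $\lceil T/p\rceil$ independent samples from $\mu$. The inequalities of Markov and Chernoff give
$$\begin{aligned}
\Pr(x\notin F)&\le\lambda_\mu(x)/\alpha&&\text{for all }x,\\
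\Pr(x\notin F)&\le e^{-\alpha T/6}&&\text{if }\lambda_\mu(x)\le\alpha/2,\\
\Pr(x\in F)&\le e^{-T\lambda_\mu(x)/8}&&\text{if }\lambda_\mu(x)\ge2\alpha.
\end{aligned}\tag{7}$$

Fix a small absolute constant $\alpha>0$ and put $\theta=\alpha/1000$. Let $K_0$ be a power of two that is sufficiently large in terms of $\alpha$.

**Proposition 6.** Let $K_0\le K\le q^{1/100}$ and $u=\lceil q^3/K\rceil$. There is a family $\mathcal D_K$ of $K^{O(q\log q)}$ sets, each of size at most $K^{14}q^3$, with the following property. Whenever $|U|=|V|=u$ and $d(U,V)\le2\theta$, some member of $\mathcal D_K$ contains at least half of $U$.

*Proof.* Fix $U$ and $V$. We construct the required set from $O(q\log K)$ sample points. Note that $pu\ge q^2/(2K)$. Write
$$\lambda=\lambda_U,\qquad a=\lambda-1,\qquad w=(1+\lambda)^{64}.$$
The implicit constants in Steps 1–4 do not depend on $\alpha$.

**Step 1: regular and irregular points.** For a tuple $Y$ of points of $U$, let $\eta(Y)$ be the largest number in $\{1,\frac12,\frac14,\dots\}$ that is at most $|U\cap N(N(Y))|/q^2$. Call $h\in N(Y)$ *regular for $Y$* if $h\notin B_{\eta(Y)}$, and *irregular* otherwise. By Lemma 5, at most $17$ points are regular for any given $Y$.

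With $\eta$ ranging over $1,\frac12,\frac14,\dots$, define
$$\beta(h)=\sum_{\eta:\,h\in B_\eta}\eta^{10},\qquad b(h)=a(h)^2+K^{11}\beta(h).$$
Lemma 5 and (6) give
$$\sum_hb(h)=O(K^{11}q^3).\tag{8}$$

For $j\in\{31,32\}$, the number of tuples $Y\in(U\cap N(h))^j$ for which $h$ is irregular is
$$O\big((pu)^j(1+\lambda(h))^jK^{11}\beta(h)\big).\tag{9}$$
To prove this, note that by (H3), $Y$ has a subtuple $Y_0$ of length $21$ with $N(Y_0)=N(Y)$. All other entries lie in $U\cap N(N(Y_0))$. If $\eta(Y)=\eta<1$, this set has fewer than $2\eta q^2\le4\eta Kpu$ elements. So at most
$$\binom j{21}(pu\lambda(h))^{21}(4\eta Kpu)^{j-21}$$
tuples have $\eta(Y)=\eta$. For $\eta=1$, use the trivial bound $(pu\lambda(h))^j$. Summing over those $\eta$ with $h\in B_\eta$ gives (9).

**Step 2: an estimator for $a^{32}$.** Let $0<\varepsilon\le1$. Choose independent random sets $R_1,\dots,R_{32}\subseteq U$, including each point independently with probability $\pi=\varepsilon/(pu)$. Each set has expected size at most $2\varepsilon q$. Put
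$$\psi(h)=\prod_{i=1}^{32}\Big(\frac{|R_i\cap N(h)|}{\varepsilon}-1\Big).$$
The variables $\xi_{i,y}=(\mathbf 1[y\in R_i]-\pi)/\varepsilon$ are independent and have mean zero. They satisfy $\mathbb E|\xi_{i,y}|\le2/(pu)$ and $\mathbb E\xi_{i,y}^2\le1/(\varepsilon pu)$. The $i$th factor of $\psi(h)$ equals $a(h)+\sum_{y\in U\cap N(h)}\xi_{i,y}$. Therefore
$$\psi(h)=\sum_{I\subseteq[32]}a(h)^{32-|I|}\sum_{Y\in(U\cap N(h))^I}\ \prod_{i\in I}\xi_{i,Y_i}.$$
Monomials belonging to distinct pairs $(I,Y)$ are orthogonal.

Let $\psi_1(h)$ be the sum of the terms with $|I|\ge31$ and $h$ regular for $Y$. Put $\psi_0=\psi-\psi_1$. We have
$$\mathbb E|\psi_0(h)-1|=O(\lambda(h))\quad\text{if }\lambda(h)\le1,\tag{10}$$
$$\mathbb E|\psi_0(h)|=O(w(h)b(h)),\qquad\mathbb E\psi_0(h)^2=O(\varepsilon^{-32}w(h)b(h)),\tag{11}$$
and, for all real coefficients $c_h$,
$$\mathbb E\Big(\sum_hc_h\psi_1(h)\Big)^2=O\Big(\varepsilon^{-32}\sum_hc_h^2w(h)\Big).\tag{12}$$

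To check these, fix $I$ with $|I|=j$. The $L^1$ norms of its terms sum to at most $|a|^{32-j}(2\lambda)^j$. Their squared $L^2$ norms sum to at most $a^{64-2j}(\lambda/\varepsilon)^j$.

- For (10), the term with $j=0$ is $a^{32}=1+O(\lambda)$, and the others contribute $O(\lambda)$.
- For (11), both bounds contain the factor $a^2\le b$ when $j\le30$. When $j\ge31$, use (9) to count the terms.
- For (12), each monomial occurs in $\psi_1(h)$ for at most $17$ points $h$. Apply orthogonality, and then Cauchy–Schwarz to the coefficient of each monomial.

**Step 3: initial filters.** Let $F$ be the $\alpha$-filter of $\lceil T/p\rceil$ samples from $U$, where $T=(800/\alpha)\log K$. The samples can be chosen so that
$$|V\setminus F|\le u/4,\qquad|F|\le K^{-20}n,\qquad\sum_{h\in F:\ \lambda(h)>2\alpha}w(h)^2b(h)\le\alpha u.\tag{13}$$
Indeed, if $\lambda(h)>2\alpha$, then (7) gives
$$w(h)^2\Pr(h\in F)\le e^{-T\lambda(h)/16}\le K^{-100}.$$
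By (6)–(8), the three quantities in (13) have expectations at most $u/500$, $K^{-100}n+16Kq^3$ and $O(K^{-89}q^3)$ respectively. Markov's inequality gives (13).

Fix such an $F$. Also fix a filter $\widetilde F$ with the same properties when the roles of $U$ and $V$ are exchanged.

**Step 4: from a container for $V$ to one for $U$.** Suppose that
$$V'\subseteq F,\qquad|V'\cap V|\ge u/2,\qquad|V'|\le\delta n,\qquad\rho:=K^3\varepsilon^{-32}\delta\le1/K.$$
Define the score
$$\Phi(x)=\sum_{h\in V'}\kappa(x,h)\psi(h).$$
Run Step 2 twelve times independently. Let $U'$ be the set of points $x$ with $\Phi(x)\ge pu/10$ in all twelve runs. We claim that some outcome uses $O(\varepsilon q)$ sample points and satisfies
$$|U'\cap U|\ge3u/4,\qquad|U'|=O\big(\rho^{12}n+K^{13}\varepsilon^{-32}q^3\big).\tag{14}$$

Write $\Phi=\Phi_0+\Phi_1$, corresponding to $\psi=\psi_0+\psi_1$. Since $b\ge1$ wherever $\lambda\ge2$, (13) implies
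$$\sum_{h\in V'}w(h)^2=O(|V'|).\tag{15}$$

*Most points of $U$ are retained.* Let $x$ be uniform in $U$ and independent of the samples. Then
$$\mathbb E|\kappa(x,h)-p|=p\lambda(h),\qquad\mathbb E\kappa(x,h)^2\le\mathbb E|\kappa(x,h)|\le p(1+\lambda(h)).$$
Let $P=\{h\in V':\lambda(h)\le2\alpha\}$. At most $u/1000$ points of $V$ have $\lambda>2\alpha$, so $|P|\ge u/3$. Apply (10) on $P$, and (11) and (13) on $V'\setminus P$. This gives
$$\mathbb E\big|\Phi_0(x)-p|P|\big|\le O(\alpha p|P|)+O\Big(p\sum_{h\in V'\setminus P}w(h)^2b(h)\Big)=O(\alpha p|P|).$$
Hence $\Pr(\Phi_0(x)<pu/5)=O(\alpha)$.

By (12) and (15), $\mathbb E\Phi_1(x)^2=O(\varepsilon^{-32}p|V'|)$. Therefore
$$\Pr\big(|\Phi_1(x)|\ge pu/20\big)=O(K^2\varepsilon^{-32}\delta)\le\rho.\tag{16}$$
So $\Pr(x\notin U')=O(\alpha+1/K)$. This is at most $1/40$ by the choice of $\alpha$ and $K_0$. The first assertion of (14) thus holds with probability at least $9/10$.

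*Few points are retained in total.* By (1), the number of $x$ with $|\Phi_0(x)|\ge pu/20$ in a given run is $O(K^2\sum_{h\in V'}\psi_0(h)^2)$. By (8), (11) and (13), its expectation is $O(K^{13}\varepsilon^{-32}q^3)$.

Next apply (1) to $w\mathbf 1_{V'}$ and use (15). All but $O(q^6/|V'|)=O(Kq^3)$ points $x$ satisfy $\sum_{h\in V'\cap N(x)}w(h)=O(p|V'|)$, and hence
$$\sum_{h\in V'}\kappa(x,h)^2w(h)=O(p|V'|).$$
For each fixed such $x$, (12) gives (16). So the probability that $|\Phi_1(x)|\ge pu/20$ in all twelve runs is at most $\rho^{12}$.

A point of $U'$ has $|\Phi_0|\ge pu/20$ in some run, or $|\Phi_1|\ge pu/20$ in every run. Thus $\mathbb E|U'|$ satisfies the bound in (14). Markov's inequality, applied to $|U'|$ and to the total sample size, proves the claim.

**Step 5: iteration.** Start with $V'=F$ and $\delta=K^{-20}$. While $\delta\ge q^{-1/2}$, apply Step 4 with $\varepsilon=\delta^{1/64}$. Then $\rho=K^3\delta^{1/2}\le\delta^{1/4}\le1/K$, and
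$$|U'|=O\big(\delta^3n+K^{13}\delta^{-1/2}q^3\big)\le\delta^2n.$$
Here we used $K^{13}\delta^{-5/2}\le q^{1.38}$. The set $U'\cap\widetilde F$ contains at least half of $U$. So we may continue from this set, with $U$ and $V$ exchanged and $\delta$ replaced by $\delta^2$.

Once the density bound falls below $q^{-1/2}$, apply Step 4 with $\delta=q^{-1/2}$ and $\varepsilon=1$. Now $\rho\le q^{-0.47}$, so the output has size
$$O(K^{13}q^3)\le K^{14}q^3\le q^{-1/2}n.$$
If this output is a container for $V$ rather than for $U$, intersect it with $F$ and repeat this last step once. We obtain a set of size at most $K^{14}q^3$ that contains at least half of $U$.

The two filters use $O(q\log K)$ sample points. The values of $\varepsilon$ have bounded sum, so all later rounds together use $O(q)$ points. There are $O(\log\log q)$ sample lists. The final set is determined by $q$, $K$ and these lists, because the definitions of the filters, of $\psi$ and of $\Phi$ make no further reference to $U$ or $V$. Hence there are at most $n^{O(q\log K)}=K^{O(q\log q)}$ possible final sets. Let $\mathcal D_K$ consist of them. ∎

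## 5. Containers

A *$C$-system* is a sequence of families $\mathcal C_K$ of point sets, indexed by $K=1,2,4,\dots$, such that
$$|\mathcal C_K|\le(2K)^{Cq\log q}\qquad\text{and}\qquad|X|\le Cq^3/K\quad\text{for all }X\in\mathcal C_K.$$
The members of these families are its *containers*.

**Theorem 7.** There are an absolute constant $\gamma>0$ and an $O(1)$-system such that every probability measure $\mu$ with $d(\mu,\mu)\le\gamma$ gives mass at least $1/2$ to some container.

*Proof.* Put $\alpha_1=\theta/100$ and $\gamma=\alpha_1/100$. Consider the powers of two $K$ in $[K_0,q^{1/100}]$. Call $K$ *admissible* if there are sets $U,V$, each of size at least $q^3/K$, with
$$d(U,V)\le\theta\qquad\text{and}\qquad d(U,\mu)\le\theta.$$
Let $K$ be the least admissible value. If there is none, let $K$ be the largest power of two in the interval.

*A first approximation.* We find a set $X$ with
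$$\mu(X)\ge0.9,\qquad|X|\le K^{300}q^3,\tag{17}$$
in a family of $K^{O(q\log q)}$ sets that depends only on $q$ and $K$. If no value is admissible, the set of all points will do.

Otherwise, passing to random subsets gives $|U|=|V|=u=\lceil q^3/K\rceil$ with $d(U,V)+d(U,\mu)\le2\theta$. By Proposition 6, there is $D\in\mathcal D_K$ such that $U_0=U\cap D$ has size at least $u/2$. In particular $d(U_0,\mu)\le4\theta$.

Let $r=\lceil200p^{-1}\log q\rceil$. Call a sequence in $D^r$ *good for $U_0$* if its $\frac14$-filter $X$ satisfies
$$\{\lambda_{U_0}\le1/8\}\subseteq X\subseteq\{\lambda_{U_0}\le1/2\}.$$
Such an $X$ has $\mu(X)\ge1-32\theta$, and $|X|\le32Kq^3$ by (6). So it satisfies (17).

By (7) and a union bound, at least half of the sequences in $U_0^r$ are good. A uniform sequence in $D^r$ is therefore good with probability at least $\frac12(2K^{15})^{-r}$. A list of $2n(2K^{15})^r$ independent uniform sequences contains no good one with probability at most $e^{-n}$. There are at most $2^n$ choices of $U_0$, so one list serves for every $U_0\subseteq D$ of size at least $u/2$. Fix such a list for each $D$. The filters of the listed sequences form the required family.

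*Refinement.* If $K=K_0$, put $X$ in $\mathcal C_K$. Otherwise $K/2$ lies in our interval and is not admissible.

Let $U_1$ be the intersection of $X$ with the $\alpha_1$-filter of $\lceil T/p\rceil$ samples from $\mu$, where $T=(4000/\alpha_1)\log K$. By (7), the expected $\mu$-mass removed from $X$ is at most $\gamma/\alpha_1=1/100$. Also, $\lambda_\mu(x)\Pr(x\in U_1)\le K^{-500}$ whenever $\lambda_\mu(x)\ge2\alpha_1$. So we can choose the samples such that
$$\mu(U_1)\ge0.8,\qquad\sum_{x\in U_1:\ \lambda_\mu(x)\ge2\alpha_1}\lambda_\mu(x)\le\alpha_1q^3/K.$$
There are $K^{O(q\log q)}$ possibilities for $U_1$.

If $|U_1|<2q^3/K$, put $U_1$ in $\mathcal C_K$. Otherwise $d(U_1,\mu)\le3\alpha_1\le\theta$. The set $V_1=\{\lambda_{U_1}\le\theta\}$ is determined by $U_1$, and it satisfies $\mu(V_1)\ge0.97$ and $d(U_1,V_1)\le\theta$. Since $K/2$ is not admissible, $|V_1|<2q^3/K$. Put $V_1$ in $\mathcal C_K$. ∎

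We now convert this theorem into the form needed for the colouring. Let $f$ map a finite index set $I$ to the points. For a point $z$, let
$$I_z=\{i\in I:f(i)\in z^\perp\setminus\{z\}\}.$$
Call $z$ *active for $I$* if it is the midpoint of a special pair in $f(I)$, and define
$$R_f(I)=\sum_{z\text{ active}}(|I_z|-1).$$
This quantity does not increase when $I$ is replaced by a subset.

**Lemma 8.** For every $A>0$ there is $C=C(A)$ such that, for all large $q$, some $C$-system has the following property. Whenever $R_f(I)\le A|I|\log q$, some container contains $f(i)$ for at least $|I|/8$ indices $i\in I$.

*Proof.* We enlarge the system of Theorem 7. Put $m=|I|\ge1$ and $\Delta=\gamma m/(100q)$.

As long as some cone contains the images of at least $\Delta$ remaining indices, remove those indices. At most $100q/\gamma$ cones are used. Their union has size $O(q^3)$, and there are $e^{O(q\log q)}$ such unions. Add them all to $\mathcal C_1$. If at least $m/2$ indices were removed, we are done.

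Otherwise a set $I'$ of at least $m/2$ indices remains, and each cone contains the images of fewer than $\Delta$ of them. Let $I''$ be the set of $i\in I'$ such that $f(i)$ is special to $f(j)$ for at least $10\Delta$ indices $j\in I'$.

*Case 1: $|I''|<m/4$.* Let $\mu$ be the image under $f$ of the uniform measure on $I'\setminus I''$. For each $i$ in this set, fewer than $11\Delta$ indices of $I'$ map into $N(f(i))$. Thus $d(\mu,\mu)\le44\Delta/(pm)\le\gamma$. Theorem 7 gives a container for at least $m/8$ indices.

*Case 2: $|I''|\ge m/4$.* Form a random set $Z$ by including each point $z$ active for $I'$ independently with probability $|I'_z|/\Delta$. Then
$$\mathbb E|Z|\le2R_f(I')/\Delta=O_A(q\log q).$$
For $i\in I''$, the number of $z\in Z$ collinear with $f(i)$ is a sum of independent indicators with mean at least $10$. By Chebyshev's inequality, it is at least $2$ with probability greater than $7/8$.

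Let $X(Z)$ be the set of points that lie in at least two cones $z^\perp$ with $z\in Z$. By Markov's inequality, there is a set $Z$ of size $O_A(q\log q)$ such that at least $m/8$ indices map into $X(Z)$.

Two distinct cones share at most one point, unless their centres are collinear, in which case they share exactly a line. For each line containing at least two points of $Z$, join one such pair by an edge. By (H1), the resulting graph on $Z$ has no $4$-cycle, so it has at most $|Z|^{3/2}$ edges. Hence
$$|X(Z)|\le|Z|^2+(q+1)|Z|^{3/2}\le q^{2.6}.$$
There are $\exp(O_A(q\log^2q))$ possible sets $Z$. So we may add all the sets $X(Z)$ to $\mathcal C_K$, where $K$ is the power of two in $(q^{0.4}/2,q^{0.4}]$. ∎

## 6. Proof of Theorem 2

Only the lower bound remains to be proved. Take the $C$-system of Lemma 8 with $A=10(k+1)$. We may assume $C\ge1$. Put
$$m=\lceil2Cq\log q\rceil,\qquad M=\Big\lfloor\frac m3\Big(\frac{q^2}{2C}\Big)^k\Big\rfloor.$$
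For large $q$ we have $M\le q^{2k+2}$.

**The random graph.** Choose a uniformly random map $f$ from $[M]$ to the points. Choose independent uniform signs $\sigma(i,z)$ for all $i\in[M]$ and all points $z$. Join $i$ and $j$ in a graph $G$ if $f(i),f(j)$ are special and their midpoint $z$ satisfies $\sigma(i,z)\ne\sigma(j,z)$.

The graph $G$ is $K_4$-free. Indeed, by Lemma 3, a $K_4$ would contain three vertices whose images have a common midpoint $z$. Their three signs at $z$ cannot be pairwise different.

Fix $f$ and $I\subseteq[M]$. If $z$ is active for $I$, then the pairs in $I_z$ with special images form a complete multipartite graph with at least two parts. The parts correspond to lines through $z$. So $I$ is independent exactly when $\sigma(\cdot,z)$ is constant on $I_z$ for every active $z$. This has probability $2^{-R_f(I)}$.

Since $\sum_{j\ge1}M^jM^{-3j}=o(1)$, with probability $1-o(1)$ every independent set $I$ of $G$ satisfies
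$$R_f(I)\le3|I|\log_2M\le A|I|\log q.\tag{18}$$

**Independent copies.** Take $k$ independent copies $G_1,\dots,G_k$ of $G$, with maps $f_1,\dots,f_k$. For a fixed $m$-set $I$ and a fixed $a\le k$, the probability that $f_a(I)$ lies in a container is at most
$$\sum_{K=1,2,4,\dots}(2K)^{m/2}\Big(\frac C{Kq^2}\Big)^m\le\Big(\frac{2C}{q^2}\Big)^m.$$
The probability that some $m$-set has this property for all $k$ maps is therefore at most
$$\Big(\frac{eM}m\Big)^m\Big(\frac{2C}{q^2}\Big)^{km}\le(e/3)^m=o(1).$$
So with probability $1-o(1)$ there is no such $m$-set, and (18) holds for every $G_a$.

On this event, no set of $8^km$ vertices is independent in all the $G_a$. Otherwise we could apply Lemma 8 to $f_1,\dots,f_k$ in turn, each time keeping at least an eighth of the current set. This would leave an $m$-set that every $f_a$ maps into a container.

**The colouring.** Let $j$ be the number of indices $a$ with $s_a=3$, so that $S=2k-j$. Let $W$ be the set of vertices in $\{2,\dots,M\}$ that are adjacent to vertex $1$ in every $G_a$ with $s_a=3$.

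Condition on the images and signs of vertex $1$. The other vertices then belong to $W$ independently, each with probability
$$\Big(\frac{q^4+q^3}{2n}\Big)^j\ge(4q)^{-j}.$$
Hence $|W|=\Omega_k(mq^S)$ with probability $1-o(1)$. Each $G_a[W]$ is $K_{s_a}$-free, since neighbourhoods in a $K_4$-free graph are triangle-free.

Fix an outcome with all these properties. Give each pair in $W$ the least colour $a$ for which it is an edge of $G_a$, and colour $k+1$ if there is none. This colouring shows that
$$r(s_1,\dots,s_k,8^km)>|W|=\Omega_k(q^{S+1}\log q).$$

Given a large $t$, put $x=t/(4\cdot8^kC\log t)$. By the prime number theorem for arithmetic progressions, there is a prime $q\equiv2\pmod3$ in $[x/2,x]$. Then $8^km\le t$, and so
$$r(s_1,\dots,s_k,t)=\Omega_k\big(t^{S+1}/\log^St\big).$$
This proves Theorem 2. Theorem 1 is the case $k=1$, $s_1=4$. ∎

## References

1. M. Ajtai, J. Komlós and E. Szemerédi, A note on Ramsey numbers, *J. Combin. Theory Ser. A* 29 (1980), 354–360.
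2. N. Alon and V. Rödl, Sharp bounds for some multicolor Ramsey numbers, *Combinatorica* 25 (2005), 125–141.
3. B. Andrades, M. Campos and R. Morris, On the multicolour Ramsey numbers $R(3,3,k)$, arXiv:2609.28455.
4. L. Bader and G. Lunardon, Generalized hexagons and BLT-sets, in *Finite Geometry and Combinatorics*, Cambridge University Press, 5–16.
5. D. Bradač, Off-diagonal Ramsey numbers, arXiv:2605.28793.
6. A. E. Brouwer, A. M. Cohen and A. Neumaier, *Distance-Regular Graphs*, Springer, 1989.
7. K. Chen, A note on the logarithmic exponent of Ramsey number $r(4,t)$, arXiv:2610.15293.
8. J. Han, F. Ihringer and H. Van Maldeghem, Optimally pseudorandom $K_4$-free graphs, arXiv:2609.32461.
9. X. He and Y. Wigderson, Multicolor Ramsey numbers via pseudorandom graphs, *Electron. J. Combin.* 27 (2020); arXiv:1910.06287.
10. W. M. Kantor, Generalized quadrangles associated with $G_2(q)$, *J. Combin. Theory Ser. A* 29 (1980), 212–219.
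11. J. H. Kim, The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$, *Random Structures Algorithms* 7 (1995), 173–207.
12. Q. Lin and Q. Zhang, The logarithmic exponent of the Ramsey number $r(4,t)$, arXiv:2610.17891.
13. S. Mattheus and J. Verstraete, The asymptotics of $r(4,t)$, *Ann. of Math.* 199 (2024), 919–941.
14. OpenAI, *The sharp logarithmic exponent of $r(5,t)$* and *Sharp logarithmic exponents for fixed off-diagonal Ramsey numbers*, preprints, 2026, github.com/openai/math.
15. W. Sawin, An improved lower bound for multicolor Ramsey numbers and a problem of Erdős, arXiv:2105.08850.
16. H. Van Maldeghem, *Generalized Polygons*, Birkhäuser, 1998.
17. Y. Wigderson, An improved lower bound on multicolor Ramsey numbers, arXiv:2009.12020.
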